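\documentclass{amsart}
\title{The Torsion Primes of Generalised Kummer Varieties via Big Witt Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ps}{\mathsf{p}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fS}{\mathfrak{S}}
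\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\begin{abstract}
Given an abelian surface, let $K_{n-1}$ be the associated generalised Kummer variety of dimension $2n-2$. For every $n$, we determine the primes that occur as torsion in $H^*(K_{n-1},\Z)$: they are exactly the primes $p$ with $p \mid n$ and $p \neq n$. In particular, the cohomology is torsion-free if and only if $n$ is prime. This answers a question of Kapfer and Menet in every dimension. We also show that the rank of the $p$-torsion grows faster than any polynomial as $n$ runs over the multiples of $p$. The main tool is an action of matrices of Big Witt Vectors on Hilbert schemes of points by integral correspondences, modelled on Ryba's description of the Grothendieck rings of wreath products.
\end{abstract}

\maketitle
\tableofcontents

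\section{Introduction}

Let $A$ be a complex abelian surface and let $n \geq 2$. The fibre over zero of the summation map $A^{[n]} \to A$ on the Hilbert scheme of $n$ points is the generalised Kummer variety $K_{n-1}$. It is a hyperk\"ahler manifold of complex dimension $2n-2$ \cite{Bea}. We prove that for every prime $p$,
\[
H^*(K_{n-1},\Z) \text{ has $p$-torsion} \quad \Longleftrightarrow \quad p \mid n \text{ and } p \neq n
\]
(Theorem \ref{main}). So the cohomology is torsion-free precisely when $n$ is prime. We also give a lower bound for the torsion in specific degrees, and its total grows faster than any polynomial along the multiples of $p$. These statements are topological, so they apply to all hyperk\"ahler manifolds of generalised Kummer type.

The rational cohomology of $K_{n-1}$ was computed in \cite{GS}. It was shown in \cite{Mar} that Hilbert schemes of points on K3 and abelian surfaces have torsion-free cohomology, and this was extended in \cite{Tot} to all smooth projective surfaces with torsion-free cohomology. The variety $K_1$ is a K3 surface. Kapfer and Menet proved that $K_2$ has torsion-free cohomology, and asked what happens in higher dimensions \cite{KM,KM2}. Hartlieb and Verni \cite{HV} studied the torsion in degree three, showing in particular that it vanishes for odd $n$. The best general result we know of is Theorem A.1 of \cite{FHL}, which excludes $p$-torsion for $p>n$. That paper records the question as open for all $n \geq 4$.

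Our method comes from \cite{Ryb}, where the Grothendieck ring of a wreath product Deligne category is described using $(W \otimes R)^\times$. Here $W$ is the ring of Big Witt Vectors and $R$ is the Grothendieck ring of the underlying category. The basic device there is a generating function which is a product of multiplicative factors, one for each cycle length. The factors have denominators, but the product is integral because it can be expanded in an integral basis of symmetric functions. We use the same device, with the points of a zero-cycle in place of the cycles of a permutation. To a matrix $a$ of Witt vectors we attach a rational correspondence $\Theta(a)$ between products of Hilbert schemes. It acts through the $l$-th ghost component of $a$ at each point of multiplicity $l$, so that
\[
\Theta(a)\Theta(b) = \Theta(ab).
\]
We prove that $\Theta(a)$ is integral by letting it act on symmetric functions. For the affine plane, the connection between such correspondences and the character rings of symmetric groups is due to Braden and Mautner \cite{BM}. Related integral operators on cohomology were constructed in \cite{QW}.

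The correspondences $\Theta(a)$ provide induction and restriction maps between Hilbert schemes. An induction theorem then rules out $p$-torsion when $p \nmid n$. When $n=p$, we show that there is no torsion, and we determine the middle cohomology as a module over the group of $p$-torsion points of $A$. Derived tensor powers of this module have torsion. For $n=pm$ with $m \geq 2$, we induce suitable classes to $K_{n-1}$ and detect them by restriction.

Section 2 fixes notation and states the results we quote. Section 3 describes rational correspondences between Hilbert schemes, and Section 4 constructs the action of Witt vectors. Sections 5 and 6 prove torsion-freeness for $p \nmid n$ and for $n=p$ respectively. Section 7 treats the middle cohomology of $K_{p-1}$. In Section 8 we construct the torsion classes and deduce the main theorem.

\section{Background}

\subsection{Symmetric Functions and Witt Vectors}
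We use the notation of \cite{Mac}, except that power sums are written $\ps_l$, because $p$ always denotes a prime. Let $\Lambda=\bigoplus_n \Lambda_n$ be the ring of symmetric functions over $\Z$. We have $h_n=\sum_{\nu \vdash n} \ps_\nu/z_\nu$ and $\ps_{pl} \equiv \ps_l^p \pmod{p\Lambda}$, and $\ps_n$ belongs to the monomial basis. The ring $\Lambda$ is a Hopf algebra in which the power sums are primitive. For $w \geq 1$ it has Hopf endomorphisms
\[
V_w(\ps_l)=\ps_{wl}, \qquad F_w(\ps_l)= \begin{cases} w\,\ps_{l/w} & \text{if } w \mid l, \\ 0 & \text{otherwise.}\end{cases}
\]
The first raises each variable to the power $w$, and the second is its adjoint for the Hall inner product.

\begin{definition}
For a sequence $\bw=(w_1,\ldots,w_k)$ of positive integers, called \emph{weights}, let $\Lambda^{\bw}$ be $\Lambda^{\otimes k}$, graded so that the power sum $\ps_l^{(i)}$ in the $i$-th factor has degree $lw_i$. A \emph{Witt matrix} is a homomorphism of graded Hopf algebras $a\colon \Lambda^{\bv} \to \Lambda^{\bw}$. Its \emph{ghost components} are the matrices $a^{(l)}$ defined by
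\[
a\big(\ps^{(i)}_{l/v_i}\big)=\sum_{j \,:\, w_j \mid l} a^{(l)}_{ji}\, \ps^{(j)}_{l/w_j} \qquad (v_i \mid l).
\]
\end{definition}

Ghost components of a composite are products of ghost components. If all weights are $1$, a Witt matrix is a matrix with entries in $W(\Z)$.

\subsection{Hilbert Schemes and Generalised Kummer Varieties}
Let $X$ be a smooth connected quasi-projective complex surface, and let $\pi\colon X^{[n]} \to X^{(n)}$ be the Hilbert--Chow morphism. For a partition $\nu=(\nu_1,\ldots,\nu_r)$ of $n$, the stratum $X_\nu \subset X^{(n)}$ consists of the cycles $\sum_s \nu_s x_s$ with the $x_s$ distinct. We call $X_{(n)}$ the small diagonal. The fibres of $\pi$ are products of punctual Hilbert schemes. The punctual Hilbert scheme of length $l$ is irreducible of dimension $l-1$ \cite{Bri}, and is paved by affine spaces \cite{ES1}.

The variety $\{(x_1,\ldots,x_r,Z) \mid \pi(Z)=\sum \nu_s x_s\} \subset X^r \times X^{[n]}$ has a unique component of maximal dimension $n+r$. We write $\iota_\nu$ for this component, viewed as a correspondence. It is the composite of Nakajima's creation correspondences. Let $\iota_l=\iota_{(l)}$, and let $\rho_l$ be $(-1)^{l-1}$ times its transpose. By \cite{ES2},
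\begin{equation}\label{constant}
\rho_l \iota_l = l.
\end{equation}

\begin{theorem}[{\cite{Gro}; \cite[Theorem 9.14]{Nak1}; \cite[\S 2(iii)]{Nak2}}]\label{fock}
Let $C$ be a line in $X=\C^2$. There is an isomorphism $H^{BM}_{2n}(\pi^{-1}(C^{(n)}),\Z) \cong \Lambda_n$ which takes the irreducible components to the monomial symmetric functions and takes $\iota_\nu[C^r]$ to $\ps_\nu$.
\end{theorem}

We write $\sigma$ for the summation map to $A$, on both $A^{(n)}$ and $A^{[n]}$, and put $\Pi=\pi_1(A) \cong \Z^4$. The pullback of $\sigma\colon A^{[n]} \to A$ along multiplication by $n$ is the trivial bundle $K_{n-1} \times A$. So $\Pi$ acts on $H^*(K_{n-1})$ through translations by $\Pi/n\Pi \cong A[n]$. We need two further results.

\begin{theorem}[\cite{Mar,Tot}]\label{markman}
The groups $H^*(A^{[n]},\Z)$ are torsion-free.
\end{theorem}

\begin{theorem}[{\cite[\S 1.1]{DL}}]\label{davisluck}
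Let the cyclic group $C_p$ act linearly on a torus $N=\mathbb{R}^a/\Z^a$, with the action on $\Z^a \setminus \{0\}$ free. Then $H^i(N/C_p,\Z)$ is torsion-free for even $i$, and $H^i_{C_p}(N,\Z)$ is torsion-free for odd $i$.
\end{theorem}

\section{Structure of the Rational Correspondences}

\begin{definition}
A \emph{weighted composition} of $n$ is a sequence $\bn=((n_1,w_1),\ldots,(n_k,w_k))$ with $n_i \geq 0$, $w_i \geq 1$ and $\sum n_iw_i=n$. Put $|\bn|=\sum n_i$, and define
\[
\pi_{\bn}\colon X^{[\bn]}=\prod_i X^{[n_i]} \to X^{(n)}, \quad (Z_i) \mapsto \sum_i w_i\,\pi(Z_i), \qquad\qquad \cP_{\bn}=R\pi_{\bn *}\Z[2|\bn|].
\]
We write $\cP_n$ for $\cP_{(n,1)}$. For a partition $\nu$, we write $\langle\nu\rangle=((1,\nu_1),\ldots,(1,\nu_r))$.
\end{definition}

Let $x=\sum_{s=1}^r \nu_sx_s$ be a point of $X_\nu$. An $\bn$-\emph{colouring} of $x$ is a function $c\colon\{1,\ldots,r\} \to \{1,\ldots,k\}$ such that $w_{c(s)} \mid \nu_s$ for all $s$ and $\sum_{c(s)=i}\nu_s=n_iw_i$ for all $i$. The fibre $\pi_{\bn}^{-1}(x)$ has dimension at most $|\bn|-r$. A component attains this dimension exactly when each $x_s$ lies in the support of only one $Z_i$. So the colourings form a basis of
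\[
M_x(\bn)=H_{2(|\bn|-r)}(\pi_{\bn}^{-1}(x),\Z)=H^{2r}(i_x^!\cP_{\bn}).
\]
These groups form a local system on each stratum. The dimension bound says that $\pi_{\bn}$ is semismall onto its image.

\begin{proposition}\label{semismall}
Let $\bmm$ and $\bn$ be weighted compositions of $n$. The following hold over $X^{(n)}$, and over any of its open subsets in the analytic topology.
\begin{enumerate}
\item The group $\Hom(\cP_{\bmm},\cP_{\bn})$ consists of the integral cycles of the maximal dimension $|\bmm|+|\bn|$ on $X^{[\bmm]} \times_{X^{(n)}} X^{[\bn]}$. In particular it is torsion-free.
\item Giving a morphism $\cP_{\bmm}\otimes\Q \to \cP_{\bn}\otimes\Q$ is equivalent to giving a map of local systems $M_x(\bmm)\otimes\Q \to M_x(\bn)\otimes\Q$ on each stratum.
\end{enumerate}
\end{proposition}

\begin{proof}
Adjunction and proper base change identify the group in (1) with the top Borel--Moore homology of the fibre product, and composition with convolution. The argument in \cite[\S 8.6]{CG} applies with any coefficients. Part (2) is the decomposition theorem for semismall maps \cite{dCM}: the complex $\cP_{\bn}\otimes\Q$ is the direct sum of the intersection complexes of these local systems.
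\end{proof}

Identities between integral morphisms may therefore be checked on colourings. The components in (1) are indexed by a stratum together with a pair of colourings, up to permuting points of equal multiplicity.

Given an $\bn$-colouring $c$ of a point of $X_\nu$, take the product over the colours of the correspondences $\iota$ from Section 2. This gives a morphism $\iota_{\nu,c}\colon\cP_{\langle\nu\rangle} \to \cP_{\bn}$. The group $M_x(\langle\nu\rangle)$ vanishes unless $x \in X_\nu$. In that case it has a basis indexed by the ways of writing $x=\sum\nu_sx_s$, and $\iota_{\nu,c}$ sends such an expression to the colouring $x_s \mapsto c(s)$.

\section{The Action of Witt Vectors}

Let $\cP_n^{\bw}$ be the direct sum of the $\cP_{\bn}$ over all weighted compositions of $n$ with weights $\bw$.

\begin{definition}
For a Witt matrix $a\colon\Lambda^{\bv} \to \Lambda^{\bw}$, let $\Theta(a)\colon\cP_n^{\bv}\otimes\Q \to \cP_n^{\bw}\otimes\Q$ be the morphism which acts on the colourings of $\sum\nu_sx_s$ by
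\[
c \mapsto \sum_{c'} \Big(\prod_s a^{(\nu_s)}_{c'(s),\,c(s)}\Big)\, c'.
\]
\end{definition}

We have $\Theta(a)\Theta(b)=\Theta(ab)$, since this holds for each ghost component. When $X=\C^2$, Theorem \ref{fock} gives
\[
H^0_{C^{(n)}}(X^{(n)},\cP_{\bn})=H^{BM}_{2|\bn|}(\pi_{\bn}^{-1}(C^{(n)}),\Z)=\Lambda_{n_1}\otimes\cdots\otimes\Lambda_{n_k}.
\]
Integral morphisms act on these lattices, and rational morphisms act on their rationalisations.

\begin{lemma}\label{action}
For $X=\C^2$, the morphism $\Theta(a)$ acts on symmetric functions as $a$.
\end{lemma}

\begin{proof}
Comparing on colourings gives $\Theta(a)\,\iota_{\nu,c}=\sum_{c'}\prod_s a^{(\nu_s)}_{c'(s),c(s)}\,\iota_{\nu,c'}$. Apply both sides to $[C^r]$. By Theorem \ref{fock}, $\iota_{\nu,c}[C^r]=\prod_s \ps^{(c(s))}_{\nu_s/v_{c(s)}}$, and similarly for $c'$. So $\Theta(a)$ and $a$ agree on products of power sums.
\end{proof}

\begin{theorem}\label{integral}
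For every surface $X$ and every Witt matrix $a$, the morphism $\Theta(a)$ is integral.
\end{theorem}

\begin{proof}
We argue by induction on $n$. We must show that each component of the cycle $\Theta(a)\colon\cP_{\bmm}\otimes\Q \to \cP_{\bn}\otimes\Q$ has integer multiplicity.

Suppose first that the component belongs to a stratum $X_\nu$ with $r \geq 2$. Choose a point $\sum\nu_sx_s$ of the stratum and disjoint coordinate balls $U_s \ni x_s$. Over the open set $\prod_s U_s^{(\nu_s)}$, the morphism $\Theta(a)$ is the external product of the morphisms $\Theta(a)$ on the $U_s^{(\nu_s)}$, because the two agree on colourings. Each factor is a restriction of the corresponding morphism for $\C^2$, which is integral by induction.

It remains to treat components over the small diagonal. Their multiplicities can be computed in a ball, so we may take $X=\C^2$. Such a component exists only if each of $\bmm$ and $\bn$ has a single nonzero number of points, say $m'$ and $n'$, and it is then unique. The integral morphism $\iota_{n'}\rho_{m'}$ is nonzero and supported over the small diagonal, so it is a multiple of this component. Hence
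\[
\Theta(a)=\Theta_0+q\,\iota_{n'}\rho_{m'}
\]
with $\Theta_0$ integral and $q \in \Q$. Both $\Theta_0$ and, by Lemma \ref{action}, $\Theta(a)$ map $\Lambda_{m'}$ into $\Lambda_{n'}$. Now $\rho_{m'}\iota_\nu=0$ for $\nu \neq (m')$, as is seen on colourings. Together with Equation \eqref{constant}, this gives $\rho_{m'}(h_{m'})=[C]$. Therefore $q\,\ps_{n'} \in \Lambda$, and $q$ is an integer.
\end{proof}

\begin{remark}
For $X=\C^2$ and all weights equal to $1$, Braden and Mautner \cite{BM} describe all morphisms between the $\cP_{\bn}$, over any field, in terms of representations of symmetric groups. We need arbitrary weights and the surface $A$, which is why we have given a direct proof.
\end{remark}

We apply the theorem to two Witt matrices. One is $f_1\otimes\cdots\otimes f_k \mapsto \prod_i V_{w_i}(f_i)$. The other is the iterated comultiplication followed by $F_{w_1}\otimes\cdots\otimes F_{w_k}$.

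\begin{definition}
The resulting integral morphisms are \emph{induction} $\mu_{\bn}\colon\cP_{\bn} \to \cP_n$ and \emph{restriction} $\Delta_{\bn}\colon\cP_n \to \cP_{\bn}$. We write $\theta_{\bn}=\mu_{\bn}\Delta_{\bn}$.
\end{definition}

Induction sends each colouring to the generator of $M_x((n,1))=\Z$. Restriction sends this generator to $\sum_c \big(\prod_s w_{c(s)}\big)c$. Thus $\theta_{\bn}$ acts on the stratum $X_\nu$ by the scalar
\begin{equation}\label{theta}
\theta_{\bn}(\nu)=\sum_c\prod_s w_{c(s)}=\Big\langle \prod_i V_{w_i}(h_{n_i}),\ \ps_\nu\Big\rangle.
\end{equation}

\begin{example}\label{idempotents}
We have $\mu_{(1,l)}=\iota_l$ and $\Delta_{(1,l)}=\rho_l$. The morphism $\theta_{\langle\nu\rangle}$ acts by $z_\nu$ on $X_\nu$ and by zero on the other strata. So the $\theta_{\langle\nu\rangle}/z_\nu$ are orthogonal idempotents of $\cP_n\otimes\Q$ whose sum is the identity.
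\end{example}

\section{Primes Not Dividing $n$}

\begin{proposition}\label{induction}
The complex $\cP_n\otimes\Z_p$ is a direct summand of a finite sum of complexes $\cP_{\bn}\otimes\Z_p$ in which each $n_i$ is a power of $p$ (possibly $1$) and each $w_i$ is prime to $p$.
\end{proposition}

\begin{proof}
It suffices to show that the corresponding $\theta_{\bn}$ generate the unit ideal of $\End(\cP_n)\otimes\Z_p$. By Proposition \ref{semismall}, this ring is a $\Z_p$-subalgebra of $\prod_{\nu\vdash n}\Z_p$. Each of its maximal ideals is therefore the kernel of evaluation at some $\nu$ modulo $p$. So for each $\nu$ we need an $\bn$ of the stated form such that $\theta_{\bn}(\nu)$ is a unit.

Form a partition $\lambda$ from $\nu$ by replacing each part $lp^j$, where $p \nmid l$, with $p^j$ parts equal to $l$. Then $\ps_\nu \equiv \ps_\lambda \pmod p$, so $\theta_{\bn}(\nu) \equiv \theta_{\bn}(\lambda)$ by Equation \eqref{theta}. Write the multiplicity of $l$ in $\lambda$ in base $p$ as $m_l=\sum_j b_{lj}p^j$. Let $\bn$ consist of $b_{lj}$ copies of $(p^j,l)$ for all $l$ and $j$. A colour of weight $l$ accepts only parts divisible by $l$. By descending induction on $l$, in any colouring of $\lambda$ the colours of weight $l$ receive exactly the parts equal to $l$. Hence
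\[
\theta_{\bn}(\lambda)=\prod_l l^{m_l}\frac{m_l!}{\prod_j (p^j!)^{b_{lj}}},
\]
which is prime to $p$ by Legendre's formula.
\end{proof}

\begin{theorem}\label{coprime}
If $p \nmid n$, then $H^*(K_{n-1},\Z)$ has no $p$-torsion.
\end{theorem}

\begin{proof}
Let $\mathcal O=\Z_p[\zeta_n]$. For a character $\chi\colon\Pi/n\Pi \to \mathcal O^\times$, let $\cL_\chi$ be the associated local system on $A$. Since $n$ is invertible in $\mathcal O$,
\[
H^*(K_{n-1}\times A,\mathcal O)=\bigoplus_\chi H^*(A^{[n]},\sigma^*\cL_\chi).
\]
By Proposition \ref{induction} and the K\"unneth formula, it is enough to show that $H^*(A^{[p^j]},\sigma^*\cL_\psi)$ is torsion-free for every power $\psi$ of $\chi$. If $\psi=1$, this is Theorem \ref{markman}.

Otherwise, $\psi$ has order prime to $p$, so there is $\gamma \in p^j\Pi$ with $\psi(\gamma) \neq 1$. This element acts trivially on the cohomology of the fibre of $\sigma\colon A^{[p^j]} \to A$. The Leray spectral sequence starts with the cohomology of the abelian group $\Pi$, which is killed by $\gamma-1$. But $\gamma-1$ acts on the coefficients by the unit $\psi(\gamma)-1$. So the cohomology vanishes.
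\end{proof}

\section{The Case $n=p$}

From now on we put $d=2(p-1)$, the complex dimension of $K_{p-1}$.

\begin{theorem}\label{prime}
The groups $H^*(K_{p-1},\Z)$ are torsion-free.
\end{theorem}

\begin{proof}
By Theorem \ref{coprime}, we may work over $\Z_p$. By Poincar\'e duality, the torsion subgroups of $H^i$ and $H^{2d+1-i}$ are isomorphic, so we may assume $i \leq d$. Let $N \subset A^p$ be the kernel of summation. Then $\overline N=N/\fS_p$ is the fibre $\sigma^{-1}(0) \subset A^{(p)}$, and $H^*(K_{p-1})$ is the cohomology of $\cP_p[-2p]$ on $\overline N$.

For $\nu \neq (1^p),(p)$, the number $z_\nu$ is prime to $p$. So the idempotent $\theta_{\langle\nu\rangle}/z_\nu$ is defined over $\Z_p$, and its image is a summand of $\cP_{\langle\nu\rangle}$. Its cohomology on $\overline N$ is a summand of the cohomology of $\{\sum\nu_sx_s=0\} \subset A^r$. This is a disjoint union of tori, so these summands contribute no torsion.

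Let $\mathcal Q$ be the remaining summand of $\cP_p[-2p]\otimes\Z_p$. Its stalks have torsion-free cohomology, because the fibres of $\pi$ are paved by affine spaces. Rationally, it is the sum of the constant sheaf and the constant sheaf of the small diagonal placed in degree $d$. Hence $\mathcal H^0\mathcal Q=\Z_p$, and the only other cohomology sheaf is $\mathcal H^d\mathcal Q$, which is torsion-free and supported on the small diagonal. For $i \leq d$, the map $H^i(\overline N,\Z_p) \to H^i(\overline N,\mathcal Q)$ is therefore injective with torsion-free cokernel.

It remains to show that $H^i(\overline N,\Z_p)$ is torsion-free for $i \leq d$. A stabiliser in $N$ is either $\fS_p$ or of order prime to $p$, and $H^j(\fS_p,\Z_p)=0$ for $0<j<d$. By the Leray spectral sequence for the map from the Borel construction to $\overline N$, the first of the maps
\[
H^i(\overline N,\Z_p) \to H^i_{\fS_p}(N,\Z_p) \to H^i_{C_p}(N,\Z_p)
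\]
is injective for $i \leq d$. The second is injective by transfer. The composite factors through $H^i(N/C_p,\Z_p)$, and $C_p$ acts freely on $\pi_1(N)\setminus\{0\}$. Theorem \ref{davisluck} now gives the result for both parities of $i$.
\end{proof}

\section{Structure of the Middle Cohomology of $K_{p-1}$}

\subsection{Twisted Coefficients}
Let $S$ be the completed group ring over $\Z_p$ of the pro-$p$ completion of $\Pi$. Let $\fa$ be its augmentation ideal, and let $B=S/\fb=\Z_p[\Pi/p\Pi]$. For $p \nmid w$, the map $\gamma \mapsto \gamma^w$ induces an automorphism $[w]$ of $S$ which preserves $\fa$ and $\fb$.

By \cite{LT}, there is a series $\phi(s)=s+\cdots \in \Z_p[[s]]$ with $\phi((1+s)^p-1)=\phi(s)^p+p\phi(s)$. Put $y_i=\phi(\gamma_i-1)$ for a basis $\gamma_1,\ldots,\gamma_4$ of $\Pi$. Then
\[
S=\Z_p[[y_1,\ldots,y_4]], \qquad \fa=(y_1,\ldots,y_4), \qquad \fb=(f_1,\ldots,f_4), \quad \text{where } f_i=y_i^p+py_i.
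\]
The ring $B$ has a basis of monomials $y^\alpha$ with $\alpha \in \{0,\ldots,p-1\}^4$, and all multi-indices below lie in this set. Let $\alpha+\mathbf e_i$ be obtained by increasing $\alpha_i$ by one, and let $\alpha^i$ be obtained by replacing $\alpha_i$ with $1$. Then $y_iy^\alpha$ equals $y^{\alpha+\mathbf e_i}$ if $\alpha_i<p-1$, and equals $-py^{\alpha^i}$ if $\alpha_i=p-1$.

A bar denotes reduction modulo $p$. Let $J$ be the radical of $\overline B=\F_p[y]/(y_1^p,\ldots,y_4^p)$. Then $J^a$ is spanned by the $y^\alpha$ with $|\alpha| \geq a$, and its annihilator is $J^{2d+1-a}$.

\begin{definition}
Let $\cL$ be the rank one local system of $S$-modules on $A$ with monodromy $\Pi \to S^\times$. Define complexes of $S$-modules
\[
D_{\bn}=R\Gamma(A^{(n)},\cP_{\bn}\otimes\sigma^*\cL), \qquad D_n=D_{(n,1)}.
\]
Tensor products of such complexes are derived and taken over $S$.
\end{definition}

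\begin{lemma}\label{twisted}
\begin{enumerate}
\item Let $Y_{\bn}$ be the fibre of $\sigma\pi_{\bn}$ over zero. Then $H^j(D_{\bn})=H^{j+2|\bn|-4}(Y_{\bn},\Z)\otimes_{\Z[\Pi]}S$, compatibly with morphisms between the $\cP_{\bn}$. In particular, $H^j(D_n)$ is a direct summand of $H^{j+2n-4}(K_{n-1},\Z_p)$, and is all of it when $n=p$.
\item We have $D_{\bn}=\bigotimes_i D_{(n_i,w_i)}$, compatibly with external products of morphisms and with permutations of the factors. For $p \nmid w$, the complex $D_{(n,w)}$ is the base change of $D_n$ along $[w]$.
\item For $p \nmid w$, we have $D_{(1,pw)}=B[-2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\sigma\pi_{\bn}$ is equivariant for translations, so it is a fibre bundle. For a $\Pi$-module $M$, Poincar\'e duality on $A$ gives $R\Gamma(A,M\otimes\Z[\Pi])=M[-4]$, and $S$ is flat over $\Z[\Pi]$. This proves the formula in (1). Tensoring $H^*(K_{n-1},\Z)$ with $S$ selects the summand of $H^*(K_{n-1},\Z_p)$ on which the prime-to-$p$ part of $A[n]$ acts trivially. Part (2) is the K\"unneth formula, since $\cL$ pulls back to $\cL\boxtimes\cL$ under addition. Part (3) is a special case of (1).
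\end{proof}

\subsection{The Lattice}
Write $D=D_p$ and $L=H^2(D)=H^d(K_{p-1},\Z_p)$. By Theorem \ref{prime}, $L$ is a unimodular lattice. The morphisms $\iota=\iota_p$ and $\rho=\rho_p$ give maps $\iota\colon B[-2] \to D$ and $\rho\colon D \to B[-2]$ with $\rho\iota=p$. We use the same letters for the induced maps between $B$ and $L$.

Identify $B$ with $\Z_p[A[p]]$. For $x \in A[p]$, let $E_x \subset K_{p-1}$ be the punctual Hilbert scheme at $x$. Then $\iota(x)=[E_x]$. Up to sign, $\rho$ is the adjoint of $\iota$ for the form on $B$ in which the group elements are orthonormal. Let $T=\ker(\rho\colon L \to B)$.

\begin{lemma}\label{trivial}
The ideal $\fa$ annihilates $T$, and annihilates $H^j(D)$ for $j \neq 2$.
\end{lemma}

\begin{proof}
These modules are torsion-free, so we may invert $p$ and use Example \ref{idempotents}. The morphism $\theta_{\langle p\rangle}=\iota\rho$ vanishes on them. For $\nu \neq (p)$, the parts of $\nu$ have no common factor, so $\sum\nu_sx_s\colon A^r \to A$ is a trivial bundle. Hence $\fa$ annihilates $H^*(D_{\langle\nu\rangle})$.
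\end{proof}

\begin{proposition}\label{code}
The image of $\overline\rho\colon\overline L \to \overline B$ is $J^d$, and the kernel of $\overline\iota\colon\overline B \to \overline L$ is $J^{d+1}$.
\end{proposition}

\begin{proof}
Let $I$ be the image of $\overline\rho$, which is an ideal. By unimodularity, $\ker\overline\iota=I^\perp$. If $\iota(b)=ph$, then $\rho(h)=b$, so $I^\perp \subset I$. For $h \in L$ we have $ph-\iota\rho(h) \in T$. Lemma \ref{trivial} then gives $\iota(\fa\rho(h)) \subset pL$, so $JI \subset I^\perp$.

The complex structures on $\Pi\otimes\mathbb R$ with a given orientation form a connected space. The generalised Kummer manifolds form a smooth proper family over it, in which the classes $[E_x]$ are locally constant. So $I$ does not depend on the complex structure. An element of $SL(\Pi)$ is an isomorphism between two of these complex tori, so $I$ is invariant under $SL_4(\F_p)$.

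The quotients $J^a/J^{a+1}$ are the truncated symmetric powers of $\F_p^4$, which are irreducible representations of $SL_4(\F_p)$ \cite{ZS}. Since $I^\perp \subset I$, the ideal $I$ is nonzero. Take $a$ maximal with $I \subset J^a$. Then $I+J^{a+1}=J^a$, and $I=J^a$ by Nakayama's lemma. Hence $I^\perp=J^{2d+1-a}$. The inclusion $I^\perp \subset I$ gives $a \leq d$, and $JI \subset I^\perp$ gives $a \geq d$.
\end{proof}

\begin{example}
For $p=2$, the ideal $J^3$ is the Reed--Muller code of dimension $5$, and we recover the description of the Kummer lattice in \cite{Nik}. For $p=3$, divisible combinations of the classes $[E_x]$ were found in \cite{KM}.
\end{example}

Put $u_\alpha=\iota(y^\alpha)$. For $|\alpha|>d$, put $v_\alpha=u_\alpha/p$, which lies in $L$ by Proposition \ref{code}. For $|\alpha|=d$, choose $v_\alpha \in L$ with $\rho(v_\alpha)=y^\alpha$, and put $t_\alpha=pv_\alpha-u_\alpha \in T$.

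\begin{lemma}\label{basis}
The $t_\alpha$ are linearly independent in $\overline T$. There is a decomposition of $S$-modules $L=L_0\oplus T'$ with $T' \subset T$, where $L_0$ has a basis consisting of the $u_\alpha$ with $|\alpha| \leq d$ and the $v_\alpha$ with $|\alpha| \geq d$. We have
\[
y_iv_\alpha=\begin{cases} v_{\alpha+\mathbf e_i} & \text{if } \alpha_i<p-1, \\ -u_{\alpha^i} & \text{if } \alpha_i=p-1. \end{cases}
\]
\end{lemma}

\begin{proof}
If $\sum c_\alpha t_\alpha \in pT$, then $\sum c_\alpha y^\alpha$ reduces to an element of $\ker\overline\iota=J^{d+1}$, so each $c_\alpha$ is divisible by $p$. Let $T'$ be a complement in $T$ to the span of the $t_\alpha$. The elements $\rho(u_\alpha)$ with $|\alpha|<d$ and $\rho(v_\alpha)$ with $|\alpha| \geq d$ form a basis of $\rho(L)$. So these $u_\alpha$ and $v_\alpha$, together with the $t_\alpha$, form a basis of a complement to $T'$. We may replace each $t_\alpha$ by $u_\alpha$. Finally, $y_i$ kills $T$, so $y_iv_\alpha=\iota(y_iy^\alpha)/p$. This gives the formula and shows that $L_0$ is a submodule.
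\end{proof}

\begin{lemma}\label{tor}
The groups $\Tor^S_*(\Z_p,L)$, $\Ext_S^*(\Z_p,L)$ and $\Ext_S^*(L,\Z_p)$ are torsion-free.
\end{lemma}

\begin{proof}
Write $h_*(M)=\Tor_*^S(\Z_p,M)$ for the Koszul homology of $y_1,\ldots,y_4$ on $M$. The second family of groups is isomorphic to $h_*(L)$ by self-duality of the Koszul complex. The third is dual to $h_*(L)$ once the latter is torsion-free. So we only treat $h_*(L)$.

Let $L'=\iota(B)\oplus T$. Then $h_*(L')$ is torsion-free, because $\fb \subset \fa$ is generated by a regular sequence and $\fa T=0$. The map $\overline\rho$ identifies $L/L'$ with $J^d$. Multiplication by $p$ defines a map $\varphi\colon L \to L'$, which induces
\[
\overline\varphi\colon J^d \to \overline{L'}=\overline B\oplus\overline T.
\]
The first component is the inclusion. The second is the projection to $J^d/J^{d+1}$ followed by the split injection $y^\alpha \mapsto t_\alpha$.

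Grade Koszul homology by the degree of the coefficients, which the differential raises by one. In degree $d$ there are no boundaries in the complex for $J^d$, so the second component is injective on homology. In degrees greater than $d$, the first component is an isomorphism on homology. So $h_*(\overline\varphi)$ is injective.

Now let $x \in h_*(L)$ be torsion. Then $\varphi(x)=0$, since $h_*(L')$ is torsion-free. So $x$ maps to zero in $h_*(L/L')$, and is the image of some $x' \in h_*(L')$. We have $px'=\varphi(x)=0$. Hence $x'=0$ and $x=0$.
\end{proof}

\begin{proposition}\label{formal}
In the derived category of $S$-modules, $D \cong \bigoplus_j H^j(D)[-j]$.
\end{proposition}

\begin{proof}
We need, for each $j$, a morphism $H^j(D)[-j] \to D$ inducing the identity on $H^j$. Such morphisms exist for each $D_{\langle\nu\rangle}$ with $\nu \vdash p$, by Lemma \ref{twisted}(3) or by triviality of the bundle $A^r \to A$. By Example \ref{idempotents}, they exist for $D$ after inverting $p$.

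By induction on $j$, assume that $\tau_{<j}D$ splits. The obstruction in degree $j$ is then a torsion element of
\[
\bigoplus_{i<j}\Ext_S^{j-i+1}(H^j(D),H^i(D)).
\]
By Theorem \ref{prime} and Lemma \ref{trivial}, each $H^i(D)$ with $i \neq 2$ is a sum of copies of $\Z_p$. Since $\Ext_S^*(\Z_p,\Z_p)$ is torsion-free, Lemma \ref{tor} shows that the obstruction vanishes.
\end{proof}

\subsection{Detecting Maps}
Put $Q=\overline B/J^p$ and $Q'=J/J^{p+1}$. Let $\cK$ be the Koszul resolution of $B$ over $S$, with generators $\xi_1,\ldots,\xi_4$ satisfying $\partial\xi_i=f_i$.

\begin{proposition}\label{detect}
There are an $S$-linear map $\kappa\colon L \to Q$ and a class $\delta \in \Ext^1_S(L,Q')$ with the following properties. We have $\kappa\iota(1)=1$, and $\delta\iota \in \Ext_S^1(B,Q')$ is represented by the cocycle $\xi_i \mapsto y_i$ on $\cK$.
\end{proposition}

\begin{proof}
Define $\kappa$ by $u_\alpha \mapsto y^\alpha$, $v_\alpha \mapsto 0$ and $T' \to 0$. Note that $d \geq p$. If $|\alpha| \geq d$ and $\alpha_i=p-1$, then $|\alpha^i| \geq d-(p-2)=p$. So $\kappa$ is $S$-linear by Lemma \ref{basis}.

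For $\delta$, consider the ring $\F_p[\epsilon,y]/(\epsilon^2,\ y_i^p+\epsilon y_i)$, which has a basis consisting of the $y^\alpha$ and the $\epsilon y^\alpha$. The $y^\alpha$ with $|\alpha|>d$ and the $\epsilon y^\alpha$ with $|\alpha|>p$ span an ideal. Indeed, if $\alpha_i=p-1$ and $|\alpha|>d$, then $y_iy^\alpha=-\epsilon y^{\alpha^i}$ and $|\alpha^i|>p$. In the quotient by this ideal, let $\mathcal M_0$ be the span of all the $y^\alpha$ and of the $\epsilon y^\alpha$ with $\alpha \neq 0$. It is an $S$-module.

Form $\mathcal M$ by adjoining to $\mathcal M_0$ basis vectors $v_\alpha$ for $|\alpha| \geq d$, with
\[
y_iv_\alpha=\begin{cases} v_{\alpha+\mathbf e_i} & \text{if } \alpha_i<p-1, \\ -y^{\alpha^i} \in \mathcal M_0 & \text{if } \alpha_i=p-1. \end{cases}
\]
We check that $y_i$ and $y_j$ commute on $v_\alpha$ for $i \neq j$. If $\alpha_i,\alpha_j<p-1$, both products give $v_{\alpha+\mathbf e_i+\mathbf e_j}$. If $\alpha_i=p-1>\alpha_j$, both give $-y^{\alpha^i+\mathbf e_j}$. If $\alpha_i=\alpha_j=p-1$, both give $\epsilon y^{(\alpha^i)^j}$. The $y_i$ act nilpotently, so $\mathcal M$ is an $S$-module.

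The $\epsilon y^\alpha$ span a submodule isomorphic to $Q'$. By Lemma \ref{basis}, the quotient is $\overline{L_0}$, with $y^\alpha \mapsto u_\alpha$. Pull this extension back along $L \to \overline{L_0}$. The element $1 \in \mathcal M_0$ lifts $\iota(1)$, and $f_i\cdot1=-\epsilon y_i$. So the class of the extension, with a suitable sign, is the required $\delta$.
\end{proof}

For $p \nmid w$, the automorphism $[w]$ preserves $\fa$, $\fb$ and the powers of $J$. So Lemma \ref{trivial} and Propositions \ref{code} and \ref{formal} hold for $D^{(w)}=D_{(p,w)}$. Lemma \ref{basis} and Proposition \ref{detect} were deduced from these, so they hold too. We use the same notation for every $w$, and fix a splitting of each $D^{(w)}$. Composing with the projection to $L[-2]$ gives morphisms
\[
\overline\rho\colon D^{(w)} \to J^d[-2], \qquad \kappa\colon D^{(w)} \to Q[-2], \qquad \delta\colon D^{(w)} \to Q'[-1].
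\]
Let $g=y^\alpha$ with $|\alpha|>d$. Define $e_g\colon B[-2] \to L[-2] \to D^{(w)}$ by $1 \mapsto v_\alpha$. Then, in the derived category,
\begin{equation}\label{eg}
p\,e_g=g\,\iota, \qquad \overline\rho\,e_g=g, \qquad \overline\rho\,\iota=0.
\end{equation}
For the first equation, note that the components of $\iota$ in the summands other than $L[-2]$ are killed by $g \in \fa$, by Lemma \ref{trivial}.

\section{Construction of Torsion Classes}

Let $n=pm$ with $m \geq 2$.

\begin{definition}
A sequence $\bw=(w_1,\ldots,w_k)$ of weights prime to $p$ with sum $m$ is \emph{admissible} if it has one of the following forms:
\begin{enumerate}
\item[(I)] $k \geq 2$, $w_1=w_2=1$ and $w_3<\cdots<w_k$;
\item[(II)] $k=2$ and $w_1=1<w_2$.
\end{enumerate}
We write $\mu_{\bw}$, $\Delta_{\bw}$ and $D_{\bw}=\bigotimes_iD^{(w_i)}$ for the objects attached to $((p,w_1),\ldots,(p,w_k))$.
\end{definition}

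Let $\xi_i^{(a)}$ denote $\xi_i$ in the $a$-th factor of $\cK^{\otimes k}$. The element $\eta_i=\xi_i^{(1)}-\xi_i^{(2)}$ is a cycle, so it defines a class in $H^{2k-1}(B[-2]^{\otimes k})$. For a monomial $g=y^\alpha$ with $|\alpha|>d$, consider the classes
\[
x=(e_g\otimes\iota\otimes\iota\otimes\cdots\otimes\iota)(\eta_i), \qquad x'=(\iota\otimes e_g\otimes\iota\otimes\cdots\otimes\iota)(\eta_i)
\]
in $H^{2k-1}(D_{\bw})$. Define $\tau_{\bw}(g,i) \in H^{2k-1}(D_n)$ to be $\mu_{\bw}(x)$ in case (I), and $\mu_{\bw}(x-x')$ in case (II).

\begin{lemma}\label{istorsion}
The class $\tau_{\bw}(g,i)$ is torsion.
\end{lemma}

\begin{proof}
By Equation \eqref{eg}, $px=g\cdot\iota^{\otimes k}(\eta_i)=px'$. This settles case (II). In case (I), exchanging the first two factors leaves $\mu_{\bw}\iota^{\otimes k}$ unchanged and negates $\eta_i$. So $2\mu_{\bw}\iota^{\otimes k}(\eta_i)=0$, and $2p\,\tau_{\bw}(g,i)=0$.
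\end{proof}

To show that these classes are nonzero, we use a form of the Mackey formula.

\begin{lemma}\label{mackey}
If $\bw$ and $\bw'$ are admissible, then
\[
\Delta_{\bw'}\,\mu_{\bw}\,(1\otimes\iota\otimes\cdots\otimes\iota)=w_2\cdots w_k\sum_\beta \beta\,(1\otimes\iota\otimes\cdots\otimes\iota),
\]
where $\beta$ runs over the weight-preserving bijections from the factors of $D_{\bw}$ to those of $D_{\bw'}$. In case (II), we also have $\Delta_{\bw}\mu_{\bw}(\iota\otimes1)=\iota\otimes\psi$ for some endomorphism $\psi$ of $D^{(w_2)}$.
\end{lemma}

\begin{proof}
We prove the corresponding identities of sheaf morphisms, which may be checked on colourings. In a colouring for the source of the first identity, each colour $a \geq 2$ is carried by a single point of multiplicity $pw_a$. The morphism $\Delta_{\bw'}\mu_{\bw}$ gives a weighted sum over all recolourings. The point of multiplicity $pw_a$ can receive the colour $b$ only if $w_b' \mid pw_a$ and $pw_a \leq pw_b'$. Since $w_b'$ is prime to $p$, this forces $w_b'=w_a$. The point then exhausts the colour $b$ and contributes a factor $w_a$. The weights of the unused colours sum to $w_1=1$. So one colour remains, of weight $1$, and it receives all the other points. This proves the first identity.

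In the second identity, the point of multiplicity $p$ cannot receive the colour of weight $w_2$. So it receives colour $1$, and the other points receive colour $2$. Hence we may take $\psi=\Theta(F_{w_2}V_{w_2})$.
\end{proof}

The morphism $\overline\rho\otimes\delta\otimes\kappa\otimes\cdots\otimes\kappa$ maps $H^{2k-1}(D_{\bw})$ to the underived tensor product $J^d\otimes Q'\otimes Q\otimes\cdots\otimes Q$. Composing with multiplication in $\overline B$ gives a homomorphism
\[
\Phi_{\bw}\colon H^{2k-1}(D_{\bw}) \to J^{d+1}/J^{d+p+1}.
\]

\begin{proposition}\label{nonzero}
We have $\Phi_{\bw}\Delta_{\bw}(\tau_{\bw}(g,i))=\pm\, w_2\cdots w_k\cdot gy_i$. If $\bw \neq \bw'$ are both of type (I), then $\Delta_{\bw'}(\tau_{\bw}(g,i))=0$.
\end{proposition}

\begin{proof}
The second statement is immediate from Lemma \ref{mackey}. For the first, recall that $\overline\rho\iota=0$. So $\Phi_{\bw}$ kills every class obtained from a tensor product of morphisms whose first factor is $\iota$. By Lemma \ref{mackey}, this removes the contribution of $x'$ in case (II), and removes every term $\beta(x)$ with $\beta(1) \neq 1$.

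If $\beta(1)=1$, then
\[
\beta(x)=(e_g\otimes\iota\otimes\cdots\otimes\iota)\big(\xi_i^{(1)}-\xi_i^{(\beta(2))}\big).
\]
The morphisms $\overline\rho e_g$ and $\kappa\iota$ are represented by chain maps on $\cK$ which vanish in positive homological degree, and which send $1$ to $g$ and to $1$ respectively. The morphism $\delta\iota$ is represented by the chain map which sends $\xi_i$ to $y_i$ and vanishes in the other degrees. So $\Phi_{\bw}(\beta(x))$ equals $\pm gy_i$ if $\beta(2)=2$, and is zero otherwise. As $w_3,\ldots,w_k$ are distinct, the only $\beta$ fixing both $1$ and $2$ is the identity.
\end{proof}

The products $gy_i$ span $J^{d+2}/J^{d+p+1}$. The dimension of this space is
\[
c_p=\#\{\alpha \in \{0,\ldots,p-1\}^4 \mid 2p \leq |\alpha| \leq 3p-2\},
\]
which is positive because $2p \leq 4(p-1)$. For instance, $c_2=1$ and $c_3=14$.

\begin{theorem}\label{main}
Let $n \geq 2$ and let $p$ be a prime.
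\begin{enumerate}
\item The cohomology $H^*(K_{n-1},\Z)$ has $p$-torsion if and only if $p \mid n$ and $p \neq n$. In particular, it is torsion-free if and only if $n$ is prime.
\item If $n=pm$ with $m \not\equiv 1 \pmod p$, then both $H^{2n-2}(K_{n-1},\Z)$ and $H^{2n-1}(K_{n-1},\Z)$ have $p$-torsion.
\item Let $n=pm$ with $m \geq 2$, and let $k \geq 2$. The $p$-torsion of $H^{2n+2k-5}(K_{n-1},\Z)$ has rank at least $c_p$ times the number of partitions of $m-2$ into $k-2$ distinct parts prime to $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{twisted}, $H^{2k-1}(D_n)$ is a direct summand of $H^{2n+2k-5}(K_{n-1},\Z_p)$. By Lemma \ref{istorsion} and Proposition \ref{nonzero}, it contains nonzero torsion whenever there is an admissible sequence with $k$ terms.

If $m \not\equiv 1 \pmod p$, then $(1,m-1)$ is admissible. This gives $p$-torsion in degree $2n-1$, and Poincar\'e duality gives it in degree $2n-2$. This proves (2). If $m \equiv 1 \pmod p$ and $m \geq 2$, then $(1,1,m-2)$ is admissible. So there is $p$-torsion whenever $p \mid n$ and $p \neq n$. Theorems \ref{coprime} and \ref{prime} give the converse, which proves (1).

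For (3), consider the finite $p$-group generated by all the classes $\tau_{\bw}(g,i)$ with $\bw$ of type (I) having $k$ terms. By Proposition \ref{nonzero}, the maps $\Phi_{\bw}\Delta_{\bw}$ together send it onto a direct sum of copies of $J^{d+2}/J^{d+p+1}$, one for each such $\bw$. These $\bw$ correspond to the partitions in the statement.
\end{proof}

Summing (3) over $k$ bounds the rank of the $p$-torsion below by the number of partitions of $n/p-2$ into distinct parts prime to $p$. For fixed $p$, this grows faster than any polynomial in $n$.

\begin{example}
The sixfold $K_3$ has $2$-torsion in degrees $6$ and $7$, and no odd torsion. The eightfold $K_4$ has torsion-free cohomology. The torsion primes of $K_5$ are $2$ and $3$, and the $3$-torsion in its middle cohomology has rank at least $14$.
\end{example}

\begin{remark}
Theorem \ref{main} determines the torsion primes completely, but part (3) is only a lower bound. We have not computed the torsion subgroups themselves for composite $n$.
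\end{remark}

\begin{thebibliography}{KM19}

\bibitem[Bea83]{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[BM22]{BM} T. Braden and C. Mautner, \emph{Perverse sheaves on symmetric products of the plane}, arXiv:2208.14351.

\bibitem[Bri77]{Bri} J. Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\,\C\{x,y\}$}, Invent. Math. 41 (1977).

\bibitem[CG97]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[dCM04]{dCM} M. A. de Cataldo and L. Migliorini, \emph{The Chow motive of semismall resolutions}, Math. Res. Lett. 11 (2004).

\bibitem[DL13]{DL} J. F. Davis and W. L\"uck, \emph{The topological $K$-theory of certain crystallographic groups}, J. Noncommut. Geom. 7 (2013); arXiv:1004.2660.

\bibitem[ES87]{ES1} G. Ellingsrud and S. A. Str\o mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. 87 (1987).

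\bibitem[ES98]{ES2} G. Ellingsrud and S. A. Str\o mme, \emph{An intersection number for the punctual Hilbert scheme of a surface}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[FHL26]{FHL} L. Fu, X. Huang and Z. Li, \emph{Supersingular Tate conjecture for irreducible symplectic varieties of known types: I}, arXiv:2609.38801.

\bibitem[GS93]{GS} L. G\"ottsche and W. Soergel, \emph{Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces}, Math. Ann. 296 (1993).

\bibitem[Gro96]{Gro} I. Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. 3 (1996).

\bibitem[HV25]{HV} M. Hartlieb and M. Verni, \emph{On the topological Brauer group of generalized Kummer varieties}, arXiv:2512.14262.

\bibitem[KM18]{KM} S. Kapfer and G. Menet, \emph{Integral cohomology of the generalized Kummer fourfold}, Algebr. Geom. 5 (2018); arXiv:1607.03431.

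\bibitem[KM19]{KM2} S. Kapfer and G. Menet, \emph{Erratum to the paper: Integral cohomology of the generalized Kummer fourfold}, arXiv:1907.07031.

\bibitem[LT65]{LT} J. Lubin and J. Tate, \emph{Formal complex multiplication in local fields}, Ann. of Math. 81 (1965).

\bibitem[Mac95]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

\bibitem[Mar07]{Mar} E. Markman, \emph{Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces}, Adv. Math. 208 (2007).

\bibitem[Nak99]{Nak1} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.

\bibitem[Nak14]{Nak2} H. Nakajima, \emph{More lectures on Hilbert schemes of points on surfaces}, arXiv:1401.6782.

\bibitem[Nik75]{Nik} V. V. Nikulin, \emph{On Kummer surfaces}, Math. USSR Izv. 9 (1975).

\bibitem[QW05]{QW} Z. Qin and W. Wang, \emph{Integral operators and integral cohomology classes of Hilbert schemes}, Math. Ann. 331 (2005).

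\bibitem[Ryb21]{Ryb} C. Ryba, \emph{The structure of the Grothendieck rings of wreath product Deligne categories and their generalisations}, Int. Math. Res. Not. (2021).

\bibitem[Tot20]{Tot} B. Totaro, \emph{The integral cohomology of the Hilbert scheme of points on a surface}, Forum Math. Sigma 8 (2020).

\bibitem[ZS90]{ZS} A. E. Zalesskii and I. D. Suprunenko, \emph{Reduced symmetric powers of natural realizations of the groups $SL_m(P)$ and $Sp_m(P)$ and their restrictions to subgroups}, Siberian Math. J. 31 (1990).

\end{thebibliography}

\end{document}
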